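\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sndp}{\textsf{SNDP}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\LP}{\mathit{LP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sse}{\subseteq}

\title{A Polynomial-Time 2-Approximation for Path-Relative\\ Survivable Network Design via Decomposition along Bonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In relative survivable network design, one seeks a cheapest subgraph that tolerates a prescribed number of edge failures as well as the input graph does. Kumar, Nan, and Swamy gave a $2$-approximation for the \emph{cut-relative} version. For the original \emph{path-relative} version of Dinitz, Koranteng, and Kortsarz, the published guarantees either restrict the demands or deteriorate as the requirements grow.

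We give a randomized polynomial-time $2$-approximation for a common generalization of both versions. The demands and requirements are arbitrary, and no fault-tolerance is lost. We show that the natural LP-relaxation decomposes into LPs with weakly-supermodular requirements, so its integrality gap is exactly $2$. To optimize over this LP, we show how to find a smallest minimal $s$-$t$ cut through a given edge in randomized polynomial time.
\end{abstract}

\section{Introduction}

An instance of the \emph{survivable-network-design problem} (\sndp) consists of an undirected multigraph $G=(V,E)$, edge costs $c\geq0$, and demands $(s_i,t_i,r_i)$. One must buy a cheapest $H\sse E$ in which $s_i$ and $t_i$ stay connected whenever fewer than $r_i$ edges fail. Equivalently, $|\delta_H(S)|\geq f(S)$ for all $S\sse V$, where $f(S)$ is the largest $r_i$ such that $S$ separates $s_i$ from $t_i$, or $0$ if there is none.

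If $G$ itself is not this well connected, one can still ask that $H$ be as reliable as $G$. In \emph{path-relative} \sndp~\cite{DKK}, $H-F$ must have an $s_i$-$t_i$ path whenever $|F|<r_i$ and $G-F$ has one. In \emph{cut-relative} \sndp~\cite{KNS}, one requires $|\delta_H(S)|\geq\min\{f(S),|\delta_G(S)|\}$ for all $S$. Kumar, Nan, and Swamy~\cite{KNS} obtained a $2$-approximation for the latter problem, and showed that the two problems differ even for one demand. We treat them together. A \emph{bond} of a connected graph is a node-set $S$ such that $S$ and $V-S$ both induce nonempty connected subgraphs.

\begin{definition}
In \emph{$\Gamma$-relative} \sndp, we are also given a connected graph $\Gamma\supseteq G$ on $V$. A set $H\sse E$ is feasible if $|\delta_H(S)|\geq\min\{f(S),|\delta_G(S)|\}$ for every bond $S$ of $\Gamma$.
\end{definition}

When $\Gamma$ is complete, this is cut-relative \sndp. When $\Gamma=G$, it is path-relative \sndp\ (Section~\ref{prelim}); a disconnected $G$ is handled one component at a time.

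\subsection{Our contributions}

Let $\OPT$ be the optimal cost, and $\LP$ the value of the natural relaxation \eqref{lp}.

\begin{theorem}\label{main}
There is a randomized polynomial-time algorithm for $\Gamma$-relative \sndp, and hence for path-relative \sndp, that with probability at least $1-2^{-|V|}$ returns a feasible solution of cost at most $\min\{2\,\OPT,\ (2+1/|E|)\LP\}$. Moreover, $\OPT\leq2\,\LP$.
\end{theorem}

The problem contains \sndp, whose LP has integrality gap $2$. So the last bound is tight, and a smaller constant factor would also improve on Jain's algorithm~\cite{Jain} for \sndp. Our algorithm is Monte Carlo, and the exponent of its running time is a very large absolute constant. We have not been able to derandomize it. Also, the cut-relative results of~\cite{KNS} allow any weakly-supermodular $f$ with a separation oracle, whereas ours concern pairwise demands.

\paragraph{Technical contributions and overview.}
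There are two obstacles. The first is structural. The decomposition of~\cite{KNS} uncrosses a cut with a cut of maximum deficiency. For us, the resulting sets need not be bonds, and so need not carry any constraint. We instead uncross only selected components of these sets, and keep the paths that attach the terminals intact. This yields an analogue of their decomposition theorem (Theorem~\ref{decomp}).

The second obstacle is computational. Take one path-relative demand $(s,t,r)$, give one edge $e$ cost $1$, and make all other edges free. Then $\OPT>0$ iff $e$ lies in a minimal $s$-$t$ cut with at most $r$ edges. So \emph{any} approximation algorithm must decide this question, which is known as \emph{network diversion}. We therefore need the following subroutine.

\begin{theorem}\label{bond}
Given a connected multigraph and nodes $s\neq t$ and $u\neq v$, one can find, in randomized polynomial time, a bond with fewest boundary edges that separates both $s$ from $t$ and $u$ from $v$, or report that none exists.
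\end{theorem}

We reduce this to finding a minimum cut that splits every layer of a layered graph (Section~\ref{sec-bond}). On some layers, called anchors, the optimal cut can be guessed (Section~\ref{sec-trace}). Between consecutive anchors, both sides of the cut expand. This lets us guess a node of each side in every layer (Section~\ref{sec-gap}), after which one min-cut computation suffices. Both guessing procedures pass through logarithmically many scales, and the main work is to lose only a polynomial factor in success probability over all scales together.

\paragraph{Other related work.}
For path-relative \sndp, a $2$-approximation is known when all node pairs have the same requirement~\cite{DKK}, and when all $r_i\leq3$~\cite{DKKN}. With $k=\max_ir_i$, there is a $2^{O(k^2)}$-approximation for one demand~\cite{DKKN}, and an $O(k^2\log^2n\log\log n)$-approximation in time $n^{O(k)}$ in general~\cite{CJ}. Network diversion was introduced by Curet~\cite{Curet}. It is solved on planar graphs in~\cite{B1,B2}, which pose general undirected graphs as an open problem. Duan~\cite{Duan} gives an $O(\log n)$-approximation for a weighted three-terminal variant.

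Our proofs adapt several known ideas: Karger's use of tree packings to find small cuts~\cite{Karger}, an uncrossing argument of Beideman, Chandrasekaran, and Wang~\cite{BCW}, the sampling lemma of G\"artner and Welzl~\cite{GW}, multiplicative updates in the style of Littlestone~\cite{Lit}, and lexicographically balanced flows~\cite{Meg}.

\section{Preliminaries and notation}\label{prelim}

A set $S$ \emph{splits} $U$ if $U\cap S$ and $U-S$ are nonempty. The \emph{sides} of $S$ are $S$ and $\bar S=V-S$. The \emph{corners} of two sets are the four intersections of their sides. A function $g$ is \emph{weakly supermodular} if $g(\emptyset)=g(V)=0$ and
\[
g(A)+g(B)\leq\max\{g(A\cap B)+g(A\cup B),\ g(A-B)+g(B-A)\}\qquad\text{for all }A,B.
\]

\begin{fact}[\cite{Jain}]\label{jain}
If $g$ is integer-valued and weakly supermodular, then every non-integral extreme point of $\{x\in[0,1]^E: x(\delta(S))\geq g(S)\ \forall S\}$ has a coordinate in $[1/2,1)$.
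\end{fact}

The next fact follows by splitting off all non-terminals while preserving local edge-connectivity~\cite{Lov}, and then packing spanning trees~\cite{NW}. It is constructive.

\begin{fact}\label{pack}
Suppose that some terminals in an Eulerian multigraph are pairwise $2h$-edge-connected. Then there are $h$ trees spanning the terminals, whose edges are represented by pairwise edge-disjoint walks with no terminal in their interior.
\end{fact}

We check that $\Gamma=G$ gives path-relative \sndp; see also~\cite{DKKN}. If a bond $S$ is violated, then $F=\delta_H(S)$ is a violated fault-set. Conversely, let $F$ be a violated fault-set for demand $i$, and let $X$ be the component of $s_i$ in $H-F$. A minimal $s_i$-$t_i$ cut inside $\delta_G(X)\cup F$ has an edge outside $F$, and all its $H$-edges lie in $F$. So it is the boundary of a violated bond.

\subsection{LP-relaxation}
We use the relaxation
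\begin{equation}\label{lp}\tag{LP}
\min\bigl\{c^Tx:\ x\in[0,1]^E,\quad x(\delta_G(S))\geq\min\{f(S),|\delta_G(S)|\}\ \text{ for all bonds $S$ of $\Gamma$}\bigr\}.
\end{equation}
A bond $S$ is \emph{small} if $|\delta_G(S)|<f(S)$. Two nodes are in the same \emph{class} if no small bond separates them. Let $Z\sse E$ be the edges joining different classes. Every feasible $x$ equals $1$ on $Z$, and has $x(\delta_G(S))\geq f(S)$ for each bond $S$ that splits a class.

\section{Structure of feasible solutions: a decomposition result}

\begin{theorem}[Decomposition]\label{decomp}
For each class $U$ there is a symmetric weakly-supermodular function $f_U:2^U\to\mathbb Z$ such that the following holds. A vector $x\in[0,1]^E$ is feasible for \eqref{lp} iff it equals $1$ on $Z$ and $x(\delta_{G[U]}(T))\geq f_U(T)$ for all classes $U$ and all $T\sse U$.
\end{theorem}

The feasible region is thus a product of polytopes to which Fact~\ref{jain} applies.

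\begin{corollary}\label{half}
Every non-integral extreme point of \eqref{lp} has a coordinate in $[1/2,1)$.
\end{corollary}

We now prove the theorem. In this section, paths and components are taken in $\Gamma$. Add a demand with requirement $0$ for every node pair; this changes nothing.

\begin{definition}
A set $X$ is \emph{$U$-attached} for demand $i$ if it separates $s_i$ from $t_i$, and each of these terminals is joined to $U$ by a path inside its own side of $X$.
\end{definition}

A bond that separates $s_i$ from $t_i$ and splits $U$ is $U$-attached. Conversely, let $X$ be $U$-attached. Let $C$ be the component of $X$ containing a terminal, and $B(X)$ the component of $V-C$ containing the other terminal. Then $B(X)$ is a bond that separates the demand and splits $U$, and $\delta(B(X))\sse\delta(X)$.

Given $w\in\mathbb R_+^E$, write $w(X)$ for $w(\delta_G(X))$. The \emph{deficiency} of a set $X$ attached for demand $i$ is $r_i-w(X)$.

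\begin{lemma}[Uncrossing]\label{uncross}
Let $X$ and $Y$ be $U$-attached, and suppose that all four corners meet $U$. Call the union of the components of a corner that meet $U$ its \emph{core}. There are two opposite corners and $U$-attached sets $X_1,X_2$ such that:
\begin{enumerate}
\item[(a)] $X_1$ and $X_2$ contain the respective cores of these corners, and each avoids the other three cores;
\item[(b)] each of $X_1,X_2$ is contained in a side of $X$ or $Y$, and is attached for the demand of that set;
\item[(c)] the total deficiency of $X_1,X_2$ is at least that of $X,Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each side $S\in\{X,\bar X,Y,\bar Y\}$ contains two cores and one terminal of its demand. Say that $S$ \emph{reaches} one of these cores if a path in $S$ joins the terminal to it and avoids the other core. Every side reaches at least one core.

Suppose that for some core $K$, both sides $S,S'$ containing $K$ reach their other core. Then $S-K$ and $S'-K$ are $U$-attached and satisfy (a) and (b). An edge leaving $K$ also leaves $S\cap S'$. It is counted at most as often in $w(S-K)+w(S'-K)$ as in $w(S)+w(S')$, and other edges are unaffected. This gives (c).

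Otherwise, every core is the only core reached by some side. This is a bijection $S\mapsto K_S$ between sides and cores, so $K_X$ and $K_{\bar X}$ are opposite. Complementing $Y$ if necessary, assume $K_X\sse X\cap Y$. Let $R_S$ be the set of nodes reachable in $S$ from its terminal without entering a core. Every edge from $R_S$ to $S-R_S$ ends in $K_S$.

Let $R=R_X\cup R_{\bar X}$, and let $X^\circ$ minimize $w$ among the sets that agree with $X$ outside $R$. Define $Y^\circ$ likewise. For a set $M$ containing $K_X$ and avoiding $K_{\bar X}$, put
\[
M^+=(M-R)\cup R_X,\qquad M^-=(X-R)\cup(M\cap R).
\]
We claim that $w(M^+)+w(M^-)\leq w(M)+w(X)$. Only edges $uv$ with $u\in R$ and $v\notin R$ matter, and by symmetry we may take $u\in R_X$. If $v\in X$, then $v\in K_X$ lies in all four sets, and the contributions are equal. If $v\notin X$, the edge is counted $1-\chi_M(v)+\chi_M(u)$ times on the left and $1+|\chi_M(u)-\chi_M(v)|$ times on the right. This proves the claim, and hence $w(M^+)\leq w(M)+w(X)-w(X^\circ)$.

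Take $X_1=(X^\circ\cap Y^\circ)^+$ and $X_2=V-(X^\circ\cup Y^\circ)^+$. These sets are attached through $R_X$ and $R_{\bar X}$, and satisfy (a) and (b). By submodularity,
\[
w(X_1)+w(X_2)\leq2w(X)+w(Y^\circ)-w(X^\circ).
\]
Exchanging the roles of $X$ and $Y$ gives a second pair, of weight at most $2w(Y)+w(X^\circ)-w(Y^\circ)$. The four deficiencies sum to at least twice the total deficiency of $X,Y$. So one pair satisfies (c).
\end{proof}

\begin{lemma}\label{oneclass}
If $x$ is feasible and a bond $X$ splits two classes, then $x(\delta_G(X))>f(X)$.
\end{lemma}

\begin{proof}
Suppose not. Let $Y$ be a small bond separating the two classes. Form $U$ by picking, from each of the two classes, one node on each side of $X$. Every corner has exactly one node of $U$, so the cores are connected. With $w=x$, Lemma~\ref{uncross} gives a set $X_1$ of positive deficiency inside some side $S$.

The bond $B(X_1)$ avoids the core in $X_1$ and contains the connected set $V-S$. It also contains the other core $K$ of $S$. Indeed, $K$ is a component of $S\cap S'$ for a connected side $S'\not\sse S$, and so has a neighbor in $V-S$. Thus $B(X_1)$ separates one node of $U$ from the other three, and so splits a class. Its deficiency is positive, contradicting feasibility.
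\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Put $f_U(\emptyset)=f_U(U)=0$, and for other $T\sse U$ put
\[
f_U(T)=\max\bigl\{r_i-|\delta_G(X)-E(U)|:\ X\text{ is $U$-attached for }i,\ X\cap U=T\bigr\}.
\]
The zero demands make this finite, and it is symmetric. Weak supermodularity follows from Lemma~\ref{uncross}, with $w$ the indicator of $E-E(U)$, when all four corners are nonempty. Otherwise it follows from symmetry. A feasible $x$ satisfies the new constraints, because $B(X)$ splits $U$ and $x\leq1$.

Conversely, let $x$ satisfy the new constraints. Then it satisfies the constraint of every bond that splits at most one class. If $x$ is infeasible, move it towards the all-ones vector until it first becomes feasible. At that point, the constraint of a bond splitting two classes is tight. This contradicts Lemma~\ref{oneclass}.
\end{proof}

\section{Algorithmic implication: a $2$-approximation}

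Theorem~\ref{bond} also handles polynomially bounded nonnegative integer weights: replace an edge of weight $w$ by $(|E(\Gamma)|+1)w+1$ parallel edges. We give weight $0$ to the edges of $\Gamma$ outside $G$, and make the error probability exponentially small by repetition.

We can thus compute $Z$. A vector $x$ that equals $1$ on $Z$ is feasible iff, for every $uv\in E-Z$ and every $i$, all bonds separating both $u$ from $v$ and $s_i$ from $t_i$ have $x$-weight at least $r_i$. So we can test feasibility of vectors with a polynomially bounded common denominator, including edge-sets. This does not give exact extreme points, so our rounding uses only LP values.

For $H\sse E$, let $L(H)$ be the value of \eqref{lp} when the edges of $H$ are made free.

\begin{lemma}\label{estimate}
For $0<\eta<1$, we can compute $\tilde L(H)\in[L(H),(1+\eta)L(H)]$ in randomized time polynomial in the input size and $1/\eta$.
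\end{lemma}

\begin{proof}
Let $\theta=1/\lceil4/\eta\rceil$. Given $x\in[0,1]^E$ equal to $1$ on $Z$, round it up to multiples of $\theta/|E|$ and test the result. A violated constraint is also violated by $x$. If there is none, \emph{accept} $x$.

If $x$ is accepted, then $x'=\min\{1,x/(1-\theta)\}$ is feasible. To see this, consider a constraint with right-hand side $r$, in which $j<r$ edges have $x'_e=1$. The other edges have $x$-weight at least $r-j-\theta\geq(1-\theta)(r-j)$. The ellipsoid method~\cite{GLS} with binary search finds an accepted point of cost at most $(1+\theta)L(H)$. We return the cost of the corresponding $x'$.
\end{proof}

\paragraph{Algorithm.}
Let $\eta=1/(4|E|^2)$. For each $H_0\sse E$ with $|H_0|\leq1$, start with $H=H_0$. While $H$ is infeasible, add an edge $e\notin H$ minimizing $\tilde L(H+e)+c_e/2$. Return the cheapest set obtained.

\begin{proof}[Proof of Theorem~\ref{main}]
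Let $H$ be infeasible, and take an extreme point that attains $L(H)$ and equals $1$ on $H$. By Corollary~\ref{half}, it has value at least $1/2$ on some $e\notin H$. So $L(H+e)+c_e/2\leq L(H)$. Iterating this proves $\OPT\leq2\,\LP$.

The edge chosen by the algorithm satisfies $L(H+e)+c_e/2\leq(1+\eta)L(H)$. So the run from $H_0$ costs at most
\[
c(H_0)+2(1+\eta)^{|E|}L(H_0)\leq c(H_0)+(2+1/|E|)L(H_0).
\]
For $H_0=\emptyset$, this is the LP-relative bound. Now let $H_0$ consist of a most expensive edge of a nonempty optimal solution. Then $c(H_0)\geq\OPT/|E|$ and $L(H_0)\leq\OPT-c(H_0)$, so the cost is at most $2\,\OPT$.
\end{proof}

\section{Separation: finding a minimum bond}\label{sec-bond}

It remains to prove Theorem~\ref{bond}. From now on, graphs have unit capacities. We write $d(S)=|\delta(S)|$ for the \emph{size} of $S$, and $d(A,B)$ for the number of edges between $A$ and $B$. An \emph{$s$-$t$ bond} is a bond separating $s$ from $t$. To \emph{guess} is to choose uniformly at random.

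\subsection{Reduction to a layered problem}

We maintain sets $V=U_0\supseteq U_1\supseteq\dots\supseteq U_k\supseteq\{u,v\}$ such that, for $1\leq x\leq k$:
\begin{enumerate}
\item[(I1)] every $s$-$t$ bond that splits $U_x$ has size at least $x$;
\item[(I2)] $V-U_x$ is a union of stored $s$-$t$ bonds, each of size at most $x$.
\end{enumerate}
Initially $k=1$ and $U_1=V$. Let $N_x$ consist of the nodes of $U_x$ that are in $\{s,t\}$ or have a neighbor outside $U_x$. An $s$-$t$ bond that splits $U_k$ splits every $N_x$, since both its sides are connected.

\begin{lemma}\label{combine}
Given $i\leq j$ and a bond $B$ that splits $N_i$ and $U_j$, we can find an $s$-$t$ bond of size at most $d(B)+i-1$ that splits $U_j$.
\end{lemma}

\begin{proof}
We may assume that $B$ does not separate $s$ from $t$. Then some $g\in\delta(B)$ has an end in one of the stored bonds $Y$ that make up $V-U_i$. Otherwise these bonds and their neighbors would all lie on the side of $s$ and $t$, and so would $N_i$.

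Contract all edges outside $\delta(B)\cup\delta(Y)$. The boundary of a bond lies in a single block. If $\delta(B)$ and $\delta(Y)$ were in different blocks, the block of $\delta(B)$ would lie within one side of $Y$, namely $Y$, because of $g$. But $V-Y$ is connected and split by $B$, so it contains an edge of $\delta(B)$. Hence the contracted graph is a single block.

It therefore has an $st$-numbering~\cite{ET}, that is, a node ordering from $s$ to $t$ whose proper prefixes are all bonds. Some prefix splits $U_j$. Its boundary differs from $\delta(B)$, so by minimality it omits an edge of $\delta(B)$. Its size is thus at most $d(B)+d(Y)-1$.
\end{proof}

By (I1), a bond splitting $N_i$ and $N_j$ has size at least $j-i+1$. Every $\delta(Y)$ is a disjoint union of bond boundaries, and each set split by $Y$ is split by one of these bonds. Hence $d(Y)\geq|\{x:Y\text{ splits }N_x\}|$ for all $Y$.

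We ask whether some $X$ of size $k$ splits all of $N_1,\dots,N_k$. If not, we set $U_{k+1}=U_k$ and increase $k$. If so, we decompose $\delta(X)$ into bonds. Since equality holds above, one of them splits $N_i$ and $N_k$ and has size $k-i+1$, for some $i$. Lemma~\ref{combine} then gives an $s$-$t$ bond of size $k$ that splits $U_k$. If it separates $u$ from $v$, it is optimal by (I1). Otherwise we store its side that avoids $u$, and remove that side from $U_k$. When $k$ exceeds the number of edges, we report that no bond exists. In total there are polynomially many queries.

Each query can be put in the following form. In a \emph{layered graph}, every node has a position in $\{\frac12,1,\frac32,\dots,k+\frac12\}$. The ends of an edge are at most $\frac12$ apart, and are not at the same integer position. For an integer $x$, the \emph{layer} $V_x$ is the set of nodes at position $x$. We assume that $V_1,\dots,V_k$ are nonempty, and that
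\begin{equation}\label{promise}\tag{P}
d(Y)\geq\text{the number of layers split by }Y\qquad\text{for all }Y.
\end{equation}
A \emph{solution} is a set of size $k$ that splits $V_1,\dots,V_k$.

To build this graph, let $h(w)=\max\{x:w\in U_x\}$, and place each edge $ww'$ at $\min\{h(w),h(w')\}+\frac12$. Give $w$ a copy at every position from that of its first edge up to $h(w)+\frac12$, starting at $\frac12$ if $w\in\{s,t\}$. Join consecutive copies by $k+1$ parallel edges. Then $V_x$ consists of the copies of $N_x$, and no set of size at most $k$ separates two copies of a node.

\subsection{Solving the layered problem}

Let $G=(V,E)$ now be the layered graph, and let $m\geq2$ bound its numbers of nodes and edges. Write $G[a,b]$ for the subgraph induced by the positions in $[a,b]$. We prove the next two lemmas in Sections~\ref{sec-trace} and~\ref{sec-gap}. Both algorithms run in polynomial time.

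\begin{lemma}\label{trace}
There are a constant $\gamma$ and a randomized algorithm with the following property. Let $Y$ be connected and contain none of $V_1,\dots,V_k$ entirely. For all but at most $d(Y)/3$ of the layers $x$ that $Y$ meets, the algorithm outputs $(x,Y\cap V_x)$ with probability at least $m^{-\gamma}$.
\end{lemma}

\begin{lemma}\label{gap}
Let $X$ be a solution and $0\leq a<b\leq k+1$. Suppose that for each side $S$ of $X$,
\begin{equation}\label{support}
d(R,\bar S)\leq2\,d(R,S-R)\qquad\text{for all $R\sse S$ lying strictly between $a$ and $b$.}
\end{equation}
Given $X\cap V_a$ and $X\cap V_b$, a randomized algorithm finds with probability $m^{-O(1)}$ a node-set of $G[a,b]$ that agrees with $X$ on $V_a\cup V_b$, splits all layers in between, and has no more boundary edges in $G[a,b]$ than $X$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{bond}]
Fix a solution $X$. Call $x$ an \emph{anchor} if Lemma~\ref{trace} outputs $(x,X\cap V_x)$ or $(x,V_x-X)$ with probability at least $m^{-\gamma}$. The empty layers $0$ and $k+1$ are also anchors.

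We claim that \eqref{support} holds between consecutive anchors. Otherwise it fails for some connected $R$. Let $R$ contain $S\cap V_x$ for exactly $\lambda$ nonempty layers $x$. Applying \eqref{promise} to $S-R$ gives $\lambda\geq d(R,\bar S)-d(R,S-R)>d(R)/3$. By Lemma~\ref{trace} for $R$, one of these $\lambda$ layers is an anchor, a contradiction.

Run Lemma~\ref{trace} polynomially many times. List the outputs that split their layer, their complements, and the two empty layers. For every two entries on different layers, run Lemma~\ref{gap} polynomially many times. Keep the best result that agrees with both entries and splits all layers in between. Finally, compute a shortest chain of entries from $0$ to $k+1$. Every chain gives a set that splits all layers. With high probability, the chain through the anchors has length at most $k$.
\end{proof}

\paragraph{Windows.}
A \emph{window} is an interval $J=[a,b]$ with integer ends $a<b$. For each window, fix a maximum family of edge-disjoint $V_a$-$V_b$ paths in $G[J]$, called its \emph{canonical paths}. Fix also a minimum $V_a$-$V_b$ cut of $G[J]$, whose edges we call \emph{gates}. Each canonical path has exactly one gate, and the gates divide $G$ into a left side and a right side.

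\section{Guessing a cut on a typical layer: proof of Lemma~\ref{trace}}\label{sec-trace}

Add a node $\tau\notin Y$ with one edge to each nonempty layer. By \eqref{promise}, every set avoiding $\tau$ now has size at least the number of layers it \emph{meets}. Let $F$ be the boundary of $Y$ in the enlarged graph, so that $|F|\leq2d(Y)$. An edge \emph{lies in} an interval if one of its ends does.

Fix $C=2^{12}$, and powers of two $\eps\leq1/(320C)$ and $h_0\geq48C/\eps^2$. Guess the least power of two $h_1\geq\max\{4d(Y),2h_0\}$. A \emph{site} is a pair $(h,z)$, where the \emph{scale} $h\in[h_0,h_1]$ is a power of two and $z$ is a multiple of $h$. Its task is to pick one of the $1/\eps$ equal windows of $[z,z+h]$, and to color the canonical paths of that window \emph{in} or \emph{out}. The site is \emph{accurate} if all but at most $h/64$ of these paths lie entirely on the side of $Y$ named by their color.

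A site of scale $h_1$ guesses a window that avoids $Y$, which exists since $Y$ is connected and meets at most $d(Y)$ layers. It colors all paths out. Every other site has two \emph{parents} of scale $2h$: the nearest sites $z^-\leq z-3h$ and $z^+\geq z+2h$. Their windows lie in the site's \emph{range} $[z-5h,z+5h]$, at distance at least $h$ from $[z,z+h]$. Sites of scale $h_1$ are \emph{alive}. Another site is alive if its parents are, and at most $Ch$ edges of $F$ lie in its range.

We process the scales in decreasing order, and maintain edge weights $y_e\in(0,1]$, initially $1/(2m)$. These serve as estimates of how likely $e$ is to be in $F$.

\subsection{Processing one site}

Consider a live site with accurate parents. Let $W$ be the set of nodes between the gates of the two parents. Form a graph $G^\circ$ on $W\cup\{\sigma,\tau\}$ as follows. Keep the edges within $W+\tau$, which we call \emph{inner}. Redirect the outer end of each parent's gate to $\sigma$ if its path is colored in, and to $\tau$ otherwise. The boundary of $Y^\circ=(Y\cap W)+\sigma$ consists of at most $Ch$ inner edges, all in $F$, and at most $h/16$ gates.

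\paragraph{Step 1: sampling.}
Guess a window $J$ such that $G[J]$ has at most $\eps Ch$ edges of $F$. Sample each of its canonical paths independently with probability $p=h_0/(2h)$. With probability at least $(1-p)^{\eps Ch}=\Omega(1)$, no sampled path is split by $Y$. We condition on this.

\paragraph{Step 2: coloring the sample.}
In $G^\circ$, contract the sampled paths to terminals, and identify $\sigma,\tau$ into one more terminal, the root. Take $2/\eps$ copies of each inner edge and $2$ copies of each parent's gate. This graph is Eulerian.

A connected subset of $W$ that contains a sampled path meets at least $\eps h$ layers. If it touches a parent's gate, it meets at least $h$ layers. In either case at least $2h$ edge copies leave it. So the terminals are pairwise $2h$-edge-connected, and Fact~\ref{pack} gives $h$ trees.

Call a walk of these trees \emph{odd} if $Y^\circ$ separates its ends, where an end at the root is read as $\sigma$ or $\tau$ according to its edge. Each odd walk uses an edge of $\delta(Y^\circ)$, so there are $O(h)$ odd walks. Let $y(P)$ be the total weight of the distinct inner edges of a walk $P$. Guess one tree, and declare each of its walks odd independently with probability $\min\{y(P),1\}/2$. This determines colors for the sample, and hence a parity for every walk of every tree.

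\paragraph{Step 3: extending the colors.}
Give the edges of $G[J]$ weight $1/\eps$, and the other edges of $G^\circ$ weight $1$. Let $d'$ denote the resulting cut function. Let $Y'$ be the minimal minimizer of $d'$ that contains $\sigma$ and the sampled in-paths, and avoids $\tau$ and the sampled out-paths. Color a canonical path in iff it starts in $Y'$.

\begin{lemma}\label{sample}
With probability at least $1/2$ over the conditioned sample, correct colors in Step~2 make the site accurate.
\end{lemma}

\begin{proof}
We have $d'(Y')\leq d'(Y^\circ)\leq3Ch$. So $Y'$ splits at most $3\eps Ch$ canonical paths, while $Y$ splits at most $\eps Ch$. Any other error is a \emph{reversed} path, one that lies entirely in $Y-Y'$ or entirely in $Y'-Y$. Call a sampled path \emph{essential} if it would be reversed were it dropped from the sample. Considering one path at a time,
\[
\mathbb E[\#\text{reversed}]=\tfrac{1-p}{p}\,\mathbb E[\#\text{essential}].
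\]

Suppose that there are $q\geq2$ essential in-paths. Let $R_i$ be the part of $Y'$ that is lost when the $i$th is dropped. It contains that path and avoids $\sigma$ and all other sampled in-paths. By submodularity, $d'(Y'-R_i)\leq d'(Y')$.

Let $Y_j$ be the set of nodes of $Y'$ that lie in at most $j$ of the $R_i$. Put $R_i'=R_i\cap Y_1$, and let $\beta$ be the weight of the edges joining different sets $R'_i$. Counting edge by edge,
\[
\sum_{i=1}^q d'(Y'-R_i)\ \geq\ \sum_{j=0}^{q-1}d'(Y_j)+2\beta.
\]
For $j\geq1$, the set $Y_j$ obeys all the constraints, so $d'(Y_j)\geq d'(Y')$. Each $R_i'$ contains a canonical path. Therefore
\[
q\eps h\leq\sum_id'(R'_i)\leq d'(Y_0)+d'(Y_1)+2\beta\leq2d'(Y')\leq6Ch.
\]
The same argument applies to out-paths, so at most $12C/\eps$ paths are essential. The expected number of reversed paths is then at most $\eps h/2$. With probability at least $1/2$, there are at most $5\eps Ch\leq h/64$ errors in all.
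\end{proof}

\subsection{Amortizing the guesses}

After each scale we update the weights. For an edge $e$, let $g_e$ be the maximum of $0$ and the values $\ln(1/y(P))$, over all odd walks $P$ of this scale on which $e$ is inner. Replace $y_e$ by $y_e\exp(g_e)/2$, which is still at most $1$. The total weight is halved, and then grows by at most $1/2$ per odd walk.

At a live site, at least $7h/8$ of the trees use no gate in $\delta(Y^\circ)$. Each odd walk $P$ of these trees has an inner edge $e\in F$, and $g_e\geq\ln(1/y(P))$. Each inner edge is on at most $2/\eps$ walks. An even walk $P$ is declared even with probability at least $\exp(-y(P))$. Averaging over these trees with Jensen's inequality, Step~2 is correct with probability at least $\exp(-O(\kappa))$, where
\begin{equation}\label{cost}
\kappa=1+\frac1h\sum_{e\in F\text{ inner}}g_e+\frac1h\sum_{e\text{ inner}}y_e .
\end{equation}
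For sites of scale $h_1$, put $\kappa=1$.

The \emph{cone} of a layer $x$ consists of the sites $(h,z)$ with $|z-x|\leq15h$. It contains every site whose range meets the range of a smaller-scale site of the cone. In particular, it contains the parents of its sites.

The algorithm guesses $x$ and processes only the cone of $x$. At the end, it takes a site $(h_0,z)$ with $z\leq x\leq z+h_0$ and guesses the $O(1)$ edges of $\delta(Y^\circ)$. These determine $Y\cap V_x$, because every node of $V_x$ is connected to $\sigma$ or $\tau$ in $G^\circ$.

Call $x$ \emph{typical} if, for every scale $h$, at most $Ch$ edges of $F$ lie in $[x-20h,x+20h]$. The cone of a typical layer is alive. Among the intervals that violate this condition, we can choose disjoint ones whose triples cover all atypical layers. So at most $242|F|/C\leq d(Y)/6$ layers are atypical.

For the analysis, consider an \emph{ideal run} on all live sites in the cones of layers met by $Y$. In this run all guesses are correct, and each sample is conditioned on the good events of Step~1 and Lemma~\ref{sample}. Sites outside a cone do not influence what happens in it. Let $\kappa(x)$ be the sum of \eqref{cost} over the cone of $x$. If $x$ is typical, the algorithm outputs $(x,Y\cap V_x)$ with probability at least
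\[
m^{-O(1)}\,\mathbb E\exp(-O(\kappa(x)))\ \geq\ m^{-O(1)}\exp(-O(\mathbb E\,\kappa(x))),
\]
where the expectation is over the ideal run.

At scale $h$, the ideal run has $O(h_1/h)$ sites, and hence $O(h_1)$ odd walks. So $\sum_ey_e=O(h_1)=O(d(Y))$ at all times. Since $y_e\leq1$ always, the values $g_e$ of a fixed edge sum to $O(\log m)$ over all scales. Each site is in $O(h)$ cones, and each edge is inner for $O(1)$ sites per scale. Therefore $\sum_x\kappa(x)=O(d(Y)\log m)$, the sum being over the typical layers met by $Y$. By Markov's inequality, all but $d(Y)/6$ of them have $\mathbb E\,\kappa(x)=O(\log m)$. This proves Lemma~\ref{trace}.\qed

\section{Between two anchors: proof of Lemma~\ref{gap}}\label{sec-gap}

We work inside $G[a,b]$. For each side of $X$ we collect nodes of that side, called \emph{pins}, starting with its nodes in $V_a\cup V_b$. Let $\lambda(P,Q)$ denote the value of a minimum $P$-$Q$ cut. If $P$ and $Q$ are the pins of the two sides, and at most $u$ layers are missed by $P$ or by $Q$, then
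\begin{equation}\label{near}
\lambda(P,Q)\geq d(X)-u.
\end{equation}
To see this, extend a minimum cut by $X$ outside $[a,b]$ and apply \eqref{promise}. Once $u=0$, a minimum $P$-$Q$ cut is the desired output.

We use near-minimality as follows. Suppose $P\sse S$, $Q\cap S=\emptyset$ and $\lambda(P,Q)\geq d(S)-\eta$. Decompose a maximum $P$-$Q$ flow into edge-disjoint paths, called \emph{lines}. A line is \emph{good} if it crosses $\delta(S)$ exactly once. At most $\eta$ lines are not good, at most $2\eta$ edges of $\delta(S)$ lie on no good line, and the residual capacity leaving $S$ is at most $\eta$.

\paragraph{Arms.}
Divide each side $S$ by a minimum cut of $G[S]$ between $S\cap V_a$ and $S\cap V_b$. Let $\nu(S)$ be its value. We call the two parts the \emph{arms} of $S$, and $S\cap V_a$ and $S\cap V_b$ their \emph{bases}. The algorithm does not know the arms.

Let $Y,Y'$ be the arms of $S$, and let $R\sse Y$ avoid the base. By minimality, $d(R,Y')\leq d(R,Y-R)$. Together with \eqref{support}, this gives
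\begin{equation}\label{expand}
d(R)\leq6\,d(R,Y-R).
\end{equation}
Moreover, by \eqref{promise}, $d(R)$ is at least the number of layers that $R$ meets. In particular, $Y$ meets an interval of layers starting at its base. We guess the other end of this interval. \emph{Depth} is measured from that end, which has depth $1$, towards the base.

Suppose that $P\sse Y$ contains the base, and that $Q$ is the set of pins outside $Y$. Let $u$ count the missed layers when the pins of $Y$ are replaced by $P$. Adding $Y'$ to a minimum $P$-$Q$ cut and using \eqref{near} gives
\begin{equation}\label{neararm}
\lambda(P,Q)\geq d(S)-u-d(Y')=d(Y)-u-2\nu(S).
\end{equation}

\subsection{First pass: following an arm towards its base}

Fix an arm $Y$. A path \emph{escapes} if it starts in $Y$ and does not stay in $Y$. A multiset $\mu$ of nodes has \emph{strength} $n$ if $d(R)+\mu(Y-R)\geq n$ for all $R\sse Y$ avoiding the base. There are two examples that we need: $n$ nodes of $Y$ in distinct layers, and the starting nodes of edge-disjoint paths of which $n$ escape. Let $M=60^{10}$.

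\begin{lemma}[Spreading]\label{spread}
Let $J$ be a window, and $\mu_0$ a multiset of $N$ nodes no deeper than the shallow end of $J$. We can compute a family $\mathcal A$ of at most $MN$ edge-disjoint paths no deeper than the deep end of $J$, and a family $\mathcal B$ of at most $MN$ canonical paths of $J$, each with a marked node. If $\mu_0$ has strength $n$, then at least $2n$ paths of $\mathcal A$ escape, or at least $n/20$ paths of $\mathcal B$ have their marked node in $Y$.
\end{lemma}

\begin{proof}
Let $W$ be the shallow side of the gates of $J$. It avoids the base. We maintain a set $R\sse W$, a mass distribution $\mu$ on $V-R$, and a rate $\rho$. Initially $R=\emptyset$, $\mu=\mu_0$ and $\rho=1$. For $T\sse W-R$, put $d_R(T)=d(T,V-R-T)$. To \emph{push} $T$ is to delete its mass, put mass $\rho$ on the outer end of each edge counted by $d_R(T)$, and add $T$ to $R$.

Pushing a minimizer $T$ of $\rho\,d_R(T)-\mu(T)$ does not increase the total mass. Comparing $T$ with $T\cup T'$ shows that afterwards
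\begin{equation}\label{route}
\mu(T')\leq\rho\,d_R(T')\qquad\text{for all }T'\sse W-R.
\end{equation}
We push one minimizer, and then decrease $\rho$ continuously to $1/M$. Whenever \eqref{route} is tight for a set of positive mass, we push that set. This takes at most $m$ pushes, each found by min-cut computations.

At the end, by \eqref{route} and Menger's theorem, there are edge-disjoint paths in $G-R$ to $V-W$, of which $\lfloor M\mu(v)\rfloor$ start at each $v\in W-R$. These form $\mathcal A$. Let $\mathcal B$ consist of the canonical paths whose gate leaves $R$ or is used by $\mathcal A$, and mark the end of the gate in $W$. Every edge leaving $R$ has deposited mass at least $\rho$, which is still in place. So both families have at most $MN$ members.

Suppose that fewer than $n/20$ marked nodes are in $Y$. At any time, let
\[
\alpha=\mu(Y\cap W),\qquad l=d(Y\cap R,\ (Y\cap W)-R),\qquad \beta=d(Y\cap R)-l.
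\]
Then $\alpha\geq\rho\,(l+\mu_0(Y-R))$. By \eqref{expand}, $d(Y\cap R)\leq6l+0.3n$. Strength gives $n\leq6\alpha/\rho+0.3n$, and hence $\rho\beta\leq9\alpha$.

Consider $\Psi=\alpha+\rho\beta$. After the first push, $\Psi\geq d(Y\cap R)+\mu_0(Y-R)\geq n$. A later push of $T$ removes at most $\rho\,d_R(T\cap Y)$ from $\alpha$, by \eqref{route}. Each edge counted here either returns $\rho$ to $\alpha$ or adds $1$ to $\beta$. So pushes do not decrease $\Psi$. Between pushes, $d\Psi/d\rho=\beta\leq0.9\,\Psi/\rho$. Thus at the end $\Psi\geq nM^{-0.9}$, and $M\alpha\geq nM^{0.1}/10=6n$.

Every node of positive mass has mass at least $1/M$. So at least $3n$ paths of $\mathcal A$ start in $Y$, and fewer than $n/20$ of them stay in $Y$.
\end{proof}

Say that $J$ \emph{succeeds} if at least $n/40$ paths of $\mathcal B$ lie entirely in $Y$. Otherwise $J$ \emph{fails}. In that case, either $2n$ paths of $\mathcal A$ escape, or we get $n/40$ escaping paths by cutting the paths of $\mathcal B$ at their marked nodes. The algorithm guesses which of these three outcomes holds.

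Suppose that $80$ windows with disjoint interiors fail for the same $\mu_0$. We then know a family of at most $160MN$ edge-disjoint paths, of which $2n$ escape. It is either one of the families $\mathcal A$, or the union of the $80$ cut-up families $\mathcal B$. We call it a \emph{probe}, and replace $\mu_0$ by its starting nodes, which have strength $2n$.

\paragraph{The schedule.}
Let $D$ be a sufficiently large constant power of two, and $g_0=8\log_2D$. Guess a pin of $Y$ in each of its layers of depth at most $D$. Divide each depth range $[2^r,2^{r+1}]$ with $2^r\geq D$ into $D$ equal windows, truncating at the base. We process these $O(\log m)$ windows by increasing depth. In each successful window, we guess a path of $\mathcal B$ that lies in $Y$, and pin it.

The windows are grouped into \emph{eras}. An era ends at its first successful window of index at least $D$, or at the base. If that window has length $w$ and deep end $\ell_0$, the next era starts afresh, with $\mu_0$ equal to $w$ nodes of the pinned path in distinct layers. Note that $w\geq\ell_0/(2D)$. The first era starts from the pin at depth $\ell_0=D$, with $w=1$.

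The $g$th probe of an era has at most $(160M)^gw$ paths, of which at least $2^gw$ escape. The first $80g_0$ failed windows of an era are \emph{critical}. For $g\in\{g_0,2g_0,4g_0,\dots\}$, the $g$th probe \emph{serves} the failed windows numbered $80g+1,\dots,160g$. We record three properties.

\begin{enumerate}
\item[(E1)] \emph{A probe lies no deeper than the shallow end of any window it serves. If that window has deep end $\ell$, then $2^gw\geq D^2\ell$.} An era has at most $D$ successes, so $\ell\leq2^{2+160g/D}\ell_0\leq8D\,2^{g/2}w$. Also $2^{g/2}\geq D^4$.

\item[(E2)] \emph{The critical windows that have a layer of depth at most $\ell$ contain at most $640g_0\ell/D$ layers in total.} The $D$ windows of one depth range belong to at most two eras, so at most $160g_0$ of them are critical.

\item[(E3)] \emph{The pass is correct with probability $m^{-O(1)}$, and the indices $g$ of the serving probes sum to $O(\log m)$.} In an era of $j$ windows, we guess $j$ outcomes and at most $D$ paths. Each path is correct with probability $2^{-O(j)}$. The serving indices of the era form a geometric sequence with sum $O(j)$.
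\end{enumerate}

\subsection{Three ways to add pins}

\begin{lemma}\label{bridge}
Let $I$ be an interval of layers strictly between $a$ and $b$. Suppose that at most $u$ layers are in $I$ or are missed by the pins of some side. If $\nu(S)>2u$, then with probability $m^{-O(1)}$ we can pin a node of $S$ in every layer of $I$.
\end{lemma}

\begin{proof}
Ignore the pins of $S$ whose positions are in $I$, and compute lines from the remaining pins of $S$ to those of $\bar S$. By \eqref{near}, at most $2u$ edges of $\delta(S)$ are on no good line. Among the good lines that start left of $I$, guess one that gets furthest right inside $S$, and pin its part in $S$. Do the same from the right.

Let $J$ be the interval of layers of $I$ that are still missed. If it has only one layer, guess a node. Otherwise $G[J]$ has at most $2u$ edges of $\delta(S)$, while $S$ contains more than $2u$ edge-disjoint paths across $J$. Some canonical path of $J$ must then lie in $S$. If none did, at most $2u$ canonical paths would meet $S$, and replacing them would enlarge the family. Guess such a path.
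\end{proof}

\begin{lemma}\label{probe}
Let $P\sse Y$ and $Q\cap Y=\emptyset$, with $\lambda(P,Q)\geq d(Y)-\eta$. Suppose we know at most $N$ edge-disjoint paths of depth at most $\ell'$, of which $n\geq8\eta$ escape. With probability at least $n/(4N)$, we can find a path in $Y$ from $P$ to depth at most $\ell'$.
\end{lemma}

\begin{proof}
Compute lines from $P$ to $Q$. Each known path in turn claims the first unclaimed line with which it shares an edge, if there is one.

For at least $n-2\eta$ escaping paths, the first edge leaving $Y$ is on a good line. Such a path either claims a line at or before that edge, or finds that the line through that edge is already claimed. Within each case, different paths give different lines. So at least $(n-2\eta)/2$ claimed lines have a node in $Y$ of depth at most $\ell'$. At least $n/2-2\eta\geq n/4$ of them are good. Guess a claimed line, and follow it until it first has depth at most $\ell'$.
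\end{proof}

\begin{lemma}\label{link}
Let $A,B\sse Y$ be disjoint, with the base contained in $B$. Let $Q\cap Y=\emptyset$ and $\lambda(A\cup B,Q)\geq d(Y)-\eta$. If $A$ meets more than $1001\eta$ layers, then with probability at least $1/10$ we can find a path in $Y$ from $A$ to $B$.
\end{lemma}

\begin{proof}
Contract $A$ to one node. Put $T=B\cup Q$ and $\alpha=\lambda(A,T)$. If $R\supseteq A$ avoids $T$, then $d(R\cup Y)\geq d(Y)-\eta$, and so by submodularity
\begin{equation}\label{inside}
d(R\cap Y)\leq d(R)+\eta.
\end{equation}
Since $R\cap Y$ meets more than $1001\eta$ layers, it follows that $\alpha>1000\eta$.

Take a maximum flow from $A\cup B$ to $Q$, and multiply its residual capacities by $24$. The net flow out of $A$ is at most $\alpha$, so the capacity now leaving such a set $R$ is at least $24(d(R)-\alpha)$. A multiset of nodes is \emph{routable} if its members can simultaneously send one unit each to $T$ within these capacities.

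Fix $\alpha$ edge-disjoint $A$-$T$ paths in $G$. On each path in turn, select the first node that keeps the selected multiset routable. Route the selected nodes along integral paths. Guess one of the $\alpha$ paths, follow it to its selected node, and continue along the route from that node.

We claim that at least $\alpha/8-\eta$ of the paths stay in $Y$ up to their selected node. This is clear if no node was passed over. Otherwise, each node passed over lies in a \emph{tight} set: a set that avoids $T$ and whose outgoing capacity equals its number of selected nodes. By submodularity, the union $R$ of all tight sets is tight. It contains $A$, so $d(R)\leq\alpha+\alpha/24$.

By \eqref{inside}, all but $\alpha/24+\eta$ edges of $\delta(R\cap Y)$ are the first exit from $R\cap Y$ of one of the paths. By \eqref{expand}, at least $\alpha/6$ edges of $\delta(R\cap Y)$ end in $Y-R$. No node outside $R$ is passed over, so the claim follows.

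At most $24\eta$ routes leave $Y$, and a route that stays in $Y$ ends in $B$. So at least $\alpha/8-25\eta\geq\alpha/10$ of the guesses are correct.
\end{proof}

\subsection{Second pass: closing the gaps}

Run the first pass on all four arms. Initially, both sides are \emph{unfinished}. A \emph{gap} of an arm of an unfinished side is a layer that the arm meets but its pins miss. Let $\eps=10^{-4}$, and take $D$ so large that $4(640g_0+1)/D\leq\eps$. While there is a gap, let $\ell>D$ be the largest depth of a gap, and apply the first rule that fits.

\begin{enumerate}
\item[(R1)] \emph{Some unfinished side has $\nu(S)>8\ell$.} Apply Lemma~\ref{bridge}, with $u=4\ell$, to the non-base layers of depth at most $\ell$ in each of its arms. The pins of $S$ now meet every layer, and we declare $S$ finished.

\item[(R2)] \emph{Some gap of depth more than $\ell/D$ lies in a served window.} Let $P$ consist of the base of its arm and the arm's pins deeper than $\ell$. By \eqref{neararm}, we may take $\eta=20\ell$. By (E1), the serving probe has at least $D\ell\geq8\eta$ escaping paths. Pin the path given by Lemma~\ref{probe}. This is correct with probability $2^{-O(g)}$, where $g$ is the index of the probe, and it closes all gaps in the windows that the probe serves.
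\end{enumerate}

If neither rule fits, call a layer of an arm \emph{exposed} if it has depth at most $\ell/D$, or lies in a critical window that has a layer of depth at most $\ell$. Every gap is exposed. By (E2), the four arms have at most $\eps\ell$ exposed layers, and these form $O(D\log D)=O(1)$ intervals.

\begin{enumerate}
\item[(R3)] \emph{Some unfinished side has $\nu(S)>2\eps\ell$.} Apply Lemma~\ref{bridge} to each interval of its exposed non-base layers, and declare $S$ finished.

\item[(R4)] \emph{Otherwise,} take a critical window $J$ containing a gap of depth $\ell$. Let $A$ be the pins of that arm shallower than $J$, and let $B$ consist of its base and its pins deeper than $J$. By \eqref{neararm}, we may take $\eta=5\eps\ell$. The set $A$ meets at least $(1-\eps)\ell>1001\eta$ layers. Pin the path given by Lemma~\ref{link}, which closes all gaps in $J$.
\end{enumerate}

Each round finishes a side or closes a window, so there are $O(\log m)$ rounds. In each round, the algorithm guesses the rule and the side with constant probability. Rules (R1) and (R3) are used at most twice in total, and are correct with probability $m^{-O(1)}$. Rule (R4) is correct with constant probability. Rule (R2) is used at most once per serving probe, so by (E3) all its uses are correct with probability $m^{-O(1)}$.

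At the end, the pins of both sides meet every layer, and we return a minimum cut between them. This proves Lemma~\ref{gap}, and completes the proofs of Theorems~\ref{bond} and~\ref{main}.\qed

\begin{thebibliography}{99}
\bibitem{BCW} C.~Beideman, K.~Chandrasekaran, and W.~Wang. Approximate minimum cuts and their enumeration. \emph{SOSA}, 2023.
\bibitem{B1} M.~Bentert, P.~G. Drange, F.~V. Fomin, P.~A. Golovach, and T.~Korhonen. Two-sets cut-uncut on planar graphs. \emph{ICALP}, 2024.
\bibitem{B2} M.~Bentert, P.~G. Drange, F.~V. Fomin, and S.~Simonnes. Planar network diversion. \emph{SEA}, 2025.
\bibitem{CJ} C.~Chekuri and R.~Jain. Approximation algorithms for network design in non-uniform fault models. \emph{ICALP}, 2023.
\bibitem{Curet} N.~D. Curet. The network diversion problem. \emph{Military Operations Research} 6, 2001.
\bibitem{DKK} M.~Dinitz, A.~Koranteng, and G.~Kortsarz. Relative survivable network design. \emph{APPROX}, 2022.
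\bibitem{DKKN} M.~Dinitz, A.~Koranteng, G.~Kortsarz, and Z.~Nutov. Improved approximations for relative survivable network design. arXiv:2304.06656, 2023.
\bibitem{Duan} Q.~Duan. An $O(\log n)$-approximation for three-terminal reachability-preserving minimum edge cut. arXiv:2607.20114, 2026.
\bibitem{ET} S.~Even and R.~E. Tarjan. Computing an $st$-numbering. \emph{Theoret. Comput. Sci.} 2, 1976.
\bibitem{GW} B.~G\"artner and E.~Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25, 2001.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1993.
\bibitem{Jain} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica} 21, 2001.
\bibitem{Karger} D.~R. Karger. Minimum cuts in near-linear time. \emph{J. ACM} 47, 2000.
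\bibitem{KNS} N.~Kumar, J.~Nan, and C.~Swamy. Tight guarantees for cut-relative survivable network design via a decomposition technique. \emph{ESA}, 2025. arXiv:2507.04473.
\bibitem{Lit} N.~Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning} 2, 1988.
\bibitem{Lov} L.~Lov\'asz. On some connectivity properties of Eulerian graphs. \emph{Acta Math. Acad. Sci. Hungar.} 28, 1976.
\bibitem{Meg} N.~Megiddo. Optimal flows in networks with multiple sources and sinks. \emph{Math. Programming} 7, 1974.
\bibitem{NW} C.~St.~J.~A. Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.} 36, 1961.
\end{thebibliography}

\end{document}
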